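\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\KK}{{\mathbb K}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\mm}{{\mathfrak m}}

\begin{document}

\title[Isotropic subspaces and constant rank over the reals]{Isotropic subspaces and spaces of constant rank over the reals}
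\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every fixed $k$, the least $n$ such that any $t$ alternating forms on $\RR^n$ have a common isotropic subspace of dimension $k$ is $(k-1)t/2+O(\log t)$. The real threshold is therefore asymptotic to the complex one, found by Buhler, Gupta and Harris. The same technique shows that the largest dimension of a space of real $b\times a$ matrices of constant rank $r$, with $a\le b$, is $b-r+O(\log b)$. In this second result the order of the error is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Many extremal questions on linear spaces of matrices come down to deciding whether a section of a vector bundle must vanish somewhere. Over $\CC$ a dimension count and a Chern class often give matching bounds. Over $\RR$ the dimension count remains valid, but the Chern class is replaced by a Stiefel--Whitney class, which may vanish well before the expected dimension of the zero locus becomes negative. One then has to decide whether the real problem has a different answer or whether cohomology modulo $2$ is too coarse.

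\vskip 2mm
Our main concern is the following instance. Let $N_\KK(t,k)$ be the least $n$ such that any $t$ alternating bilinear forms on $\KK^n$ vanish identically on a common subspace of dimension $k$. Buhler, Gupta and Harris proved in 1987 that $N_\CC(t,k)=k+\lceil (k-1)t/2\rceil$ for $t\ge2$. The formula fails over $\RR$. For $k\ge3$ the real upper and lower bounds known to us differ by a factor which tends to $2$ along the values $t=2^e-1$. We close this gap by showing that, for all $k,t\ge2$,
$$
\frac{(k-1)t}{2}+k\ \le\ N_\RR(t,k)\ \le\ \Big\lceil\frac{(k-1)t}{2}+k^22^k\log_2(kt)\Big\rceil .
$$
A second instance is the largest dimension $l_\RR(r;a,b)$ of a space of real $b\times a$ matrices of constant rank $r$. For all $1\le r\le a\le b$ we obtain
$$
b-r+1\ \le\ l_\RR(r;a,b)\ \le\ b-r+18\log_2b+5 .
$$
In neither problem do we determine the exact value.

\vskip 2mm
Section 2 collects the definitions, the earlier results and the theorems that we use as tools. In Section 3 we show that a nowhere vanishing section on a product of $k$ real projective spaces forces certain integers to be divisible by a high power of $2$ (see Theorem \ref{divisibility}). In Section 4 we compare this divisibility with Dyson's constant term identity and obtain the bound for isotropic subspaces (see Theorems \ref{frames} and \ref{main}). Section 5 treats spaces of constant rank (see Theorem \ref{constant}). The last section lists what remains open.

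\vskip 2mm
\noindent{\bf Notation.} We write $\xi$ for the tautological line bundle on a real projective space, and $\xi_i$ for its pullback from the $i$-th factor of a product. The ring of Witt vectors of $\overline\FF_2$ is denoted by $W$ and its valuation by $\nu$, with $\nu(2)=1$. For variables $Z=(Z_1,\dots,Z_k)$ we set $\Delta=\prod_{i<j}(Z_i-Z_j)$.

\section{Preliminaries}

We begin with the two invariants and with what is known about them.

\begin{Definition}
Let $\omega_1,\dots,\omega_t$ be alternating bilinear forms on $\KK^n$. A subspace is \emph{isotropic} if every $\omega_s$ restricts to zero on it. We denote by $N_\KK(t,k)$ the least $n$ such that any $t$ alternating forms on $\KK^n$ have an isotropic subspace of dimension $k$.
\end{Definition}

\begin{Proposition}\label{elementary}
For $\KK=\RR$ or $\CC$ we have
$$
\frac{(k-1)t}{2}+k\le N_\KK(t,k)\le (k-1)(t+1)+1 .
$$
\end{Proposition}

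\begin{proof}
Both bounds are standard. Being isotropic imposes $t\binom k2$ independent linear conditions on the forms for each given $k$-dimensional subspace. If $k(n-k)<t\binom k2$, the tuples of forms with a complex isotropic subspace of dimension $k$ therefore lie in a proper Zariski closed set, and some real tuple is outside it. For the upper bound, let $U$ be isotropic of dimension $i<k$. The vectors orthogonal to $U$ for all the forms make up a space of dimension at least $n-ti$. If $n>(k-1)(t+1)$ this exceeds $i$, and $U$ can be enlarged.
\end{proof}

\begin{Theorem}
For $t\ge2$ we have $N_\CC(t,k)=k+\lceil (k-1)t/2\rceil$.
\end{Theorem}

\begin{proof}
This is the main theorem of \cite{BGH}.
\end{proof}

Over the reals the upper bound of Proposition \ref{elementary} can be attained.

\begin{Example}\label{quaternions}
Take the three imaginary components of the standard Hermitian form on $\HH^{k-1}=\RR^{4(k-1)}$. An orthonormal basis of an isotropic real subspace is also orthonormal over $\HH$, so it has at most $k-1$ elements. Hence $N_\RR(3,k)=4k-3$, whereas $N_\CC(3,k)$ is about $5k/2$.
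\end{Example}

We are led to the following question.

\begin{Problem}\label{problem1}
Find the growth of $N_\RR(t,k)$ in $t$ for each fixed $k$. Is it the same as over $\CC$?
\end{Problem}

Isotropic subspaces correspond to abelian subgroups and subalgebras in nilpotency class two, and this is the context in which they appear in \cite{O} and \cite{BGH}. In \cite{Q} the problem is studied as a linear analogue of Tur\'an's problem for graphs.

For $k=2$ the answer to Problem \ref{problem1} is known. If $t$ forms on $\RR^n$ have no isotropic plane, then together with the scalar product they give a nonsingular bilinear map $\RR^n\times\RR^n\to\RR^{t+1}$. The nonimmersion theorem of Davis \cite{Da}, which builds on Astey's use of Euler classes in complex cobordism \cite{As}, then yields $N_\RR(t,2)=t/2+O(\log t)$.

For $k\ge3$ the closest work we know is that of Blagojevi\'c and Karasev \cite{BK}. They consider the same question for continuous functions which are odd in each variable, as a generalization of a theorem of Rattray, and they use cohomology modulo $2$. The basic obstruction is the class of $\Delta^{t+1}$ in $\FF_2[Z]/(Z_1^n,\dots,Z_k^n)$. If $t+1$ is a power of $2$, every monomial of $\Delta^{t+1}$ modulo $2$ has an exponent equal to $(k-1)(t+1)$. For these $t$ the class gives only the upper bound of Proposition \ref{elementary}.

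\begin{Definition}
Let $1\le r\le a\le b$. A linear space of $b\times a$ matrices has \emph{constant rank} $r$ if all its nonzero elements have rank $r$. We denote by $l_\KK(r;a,b)$ the largest dimension of such a space over $\KK$.
\end{Definition}

\begin{Example}\label{banded}
(1) Multiplication by a nonzero polynomial of degree at most $b-r$ is an injective map from the polynomials of degree less than $r$ to those of degree less than $b$. After adding $a-r$ zero columns, we get $l_\KK(r;a,b)\ge b-r+1$.

(2) Let $b=2^e$ and let $r$ be its Hurwitz--Radon number, so that $r\ge 2e$. There is a nonsingular bilinear map $\RR^b\times\RR^r\to\RR^b$. Hence $l_\RR(r;a,b)\ge b\ge b-r+2\log_2b$ for $r\le a\le b$.
\end{Example}

Over $\CC$ these spaces were related to vector bundles by Sylvester \cite{Sy}, and Westwick \cite{W} proved that $l_\CC(r;a,b)\le a+b-2r+1$. The link with uniform bundles is developed in \cite{EM}. Over $\RR$ the case $r=a=b$ follows from the theorem of Adams on vector fields \cite{Ad}. Meshulam \cite{Me} and Lam and Yiu \cite{LY} related the general case to the geometric dimension of bundles on real projective spaces, which gives exact values when the rank or the corank is small.

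\begin{Problem}\label{problem2}
Find the order of magnitude of the largest possible excess of $l_\RR(r;a,b)$ over $b-r+1$, in terms of $b$.
\end{Problem}

We end the section by stating our three tools. Fix $k\ge2$ and a formal group of height $k$ over $\overline\FF_2$. Let $F$ be its universal deformation, a formal group law over the Lubin--Tate ring $E_0=W[[u_1,\dots,u_{k-1}]]$. We write $[2](X)=X+_FX$.

\begin{Theorem}[Goerss--Hopkins--Miller, {\cite[Section 7]{GH}}]\label{ghm}
There is an $E_\infty$ ring spectrum $E$ with $\pi_*E=E_0[u^{\pm1}]$, $|u|=2$, and with a complex orientation in degree $0$ whose formal group law is $F$.
\end{Theorem}

Thus a complex vector bundle on $Y$ has an Euler class $e\in E^0(Y)$. It is multiplicative on direct sums and it vanishes if there is a nowhere vanishing section. For line bundles we have $e(L\otimes L')=e(L)+_Fe(L')$.

\begin{Theorem}[Drinfeld, {\cite[Proposition 4.3]{Dr}}]\label{drinfeld}
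There is a complete regular local ring $(D,\mm)$ of dimension $k$, finite and flat over $E_0$ and with residue field $\overline\FF_2$, together with a homomorphism $\varphi:(\ZZ/2)^k\to(\mm,+_F)$, such that
\begin{enumerate}
\item the images $z_1,\dots,z_k$ of the standard basis under $\varphi$ generate $\mm$;
\item the product $\prod_{v}(X-\varphi(v))$ divides $[2](X)$ in $D[[X]]$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Dyson's identity, see {\cite{Go}}]\label{dyson}
For $s\ge1$, the coefficient of $(Z_1\cdots Z_k)^{(k-1)s}$ in $\Delta^{2s}$ is $\pm(ks)!/(s!)^k$.
\end{Theorem}

\section{Euler classes on products of projective spaces}

This section contains the technical core of the paper. An example shows what has to be gained over cohomology modulo $2$.

\begin{Example}
Let $k=3$ and $t+1=4s$, with $s$ a power of $2$. An isotropic orthonormal triple in $\RR^n$ is a zero of a section of $\bigoplus_{i<j}(\xi_i\otimes\xi_j)^{\oplus4s}$ on $(\RP^{n-1})^3$. The top Stiefel--Whitney class vanishes for all $n\le8s$, although zeros are expected from $n=4s+1$ on. The bundle is complex, and its Euler class is a unit times $\Delta^{2s}$, evaluated at the Euler classes of the $\xi_i\otimes\CC$. The central coefficient of $\Delta^{2s}$ is $\pm(3s)!/(s!)^3$, which is twice an odd number. So only one factor of $2$ hides the obstruction. We will see that each factor of $2$ can be recovered by increasing $n$ by an amount which depends only on $k$.
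\end{Example}

We first describe the ring $D$ and the order of $2$ in it.

\begin{Lemma}\label{ring}
The map $W[[Z]]\to D$, $Z_i\mapsto z_i$, is surjective, and its kernel is generated by a series $\theta$ with constant term $2$. Write $1/\theta=\sum c_\alpha Z^\alpha$, with $c_\alpha\in W[1/2]$. Then for every $h\ge0$ there is an $\alpha$ such that
$$
|\alpha|\le h(2^k-1)\qquad\text{and}\qquad \nu(c_\alpha)\le-h-1 .
$$
\end{Lemma}

\begin{proof}
The map is surjective because $D$ is complete, has the same residue field as $W$, and $\mm=(z_1,\dots,z_k)$. Its kernel is a prime ideal of height one. Since $2\in\mm$, the kernel contains a series $\theta$ with constant term $2$. Such a series is a regular parameter of $W[[Z]]$, so it generates a prime ideal of height one, which must be the kernel.

Both $[2](X)$ and $\prod_v(X-\varphi(v))$ have order $2^k$ modulo $\mm$, so their quotient is a unit of $D[[X]]$. Comparing the coefficients of $X$, we find that $2$ is a unit times $\prod_{v\ne0}\varphi(v)$. Moreover $\varphi(v)\equiv\sum v_iz_i \pmod{\mm^2}$, so each factor has $\mm$-adic order $1$. The $\mm$-adic order is additive in a regular local ring. Therefore $2^h$ has order exactly $\rho=h(2^k-1)$.

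Suppose that $2^hc_\alpha\in W$ for all $|\alpha|\le\rho$. Then $P=\sum_{|\alpha|\le\rho}2^hc_\alpha Z^\alpha$ lies in $W[Z]$, and $2^h-\theta P$ has no terms of degree at most $\rho$. Passing to $D$ gives $2^h\in\mm^{\rho+1}$, a contradiction.
\end{proof}

The next result carries relations in cohomology over to $D$. Evaluating classes at torsion points of the formal group is the idea of the character theory of Hopkins, Kuhn and Ravenel \cite{HKR}. Related detection results for Brown--Peterson homology are in \cite{JW}. We need a version for finite-dimensional projective spaces, and we prove it directly.

\begin{Proposition}\label{detection}
Let $Y=\RP^{2m_1-1}\times\dots\times\RP^{2m_k-1}$ and $x_i=e(\xi_i\otimes\CC)\in E^0(Y)$. If $P\in\ZZ[Z]$ satisfies $P(x_1,\dots,x_k)=0$, then
$$
P\in(\theta,Z_1^{m_1},\dots,Z_k^{m_k})\subset W[[Z]].
$$
\end{Proposition}

\begin{proof}
Set $\overline D=D/(z_1^{m_1},\dots,z_k^{m_k})$. We must show that $P(z)=0$ in $\overline D$.

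We first construct a homology theory with coefficients $\overline D$, by the quotient construction of \cite[Chapter V]{EKMM}. The function spectrum $R$ of maps from $(\CP^\infty)^k_+$ to $E$ is an $E_\infty$ algebra over $E$. Its homotopy is even and periodic, and $\pi_0R=E_0[[Z]]$. The $E_0$-algebra map $\pi_0R\to D$, $Z_i\mapsto z_i$, is a surjection of regular local rings of dimensions $2k$ and $k$. Its kernel is thus generated by a regular sequence $g_1,\dots,g_k$. Put $g_{k+i}=Z_i^{m_i}$. Then $g_1,\dots,g_{2k}$ is a regular sequence, and the $R$-module
$$
K=R/g_1\wedge_R\dots\wedge_RR/g_{2k}
$$
has $\pi_0K=\overline D$.

Multiplication by $g_l$ on $R/g_l$ becomes zero after composing with $R\to R/g_l$. Hence it factors through an $R$-module map $\Sigma R\to R/g_l$. This map is null, because $\pi_1(R/g_l)=0$. So every $g_l$ acts null-homotopically on $K$, and $K_*(X)$ is a $\overline D$-module for every space $X$. Since $K$ is an $E$-module, we have $\overline D$-linear cap products with $E$-cohomology and cross products with $E$-homology. In particular there is a pairing $\langle\ ,\ \rangle:E^0(X)\times K_0(X)\to\overline D$.

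Let $Y_i$ be the product of the first $i$ factors of $Y$. We construct by induction classes $b_i\in K_0(Y_i)$ such that
\begin{equation}\label{evaluation}
\langle x_1^{n_1}\cdots x_i^{n_i},b_i\rangle=z_1^{n_1}\cdots z_i^{n_i}\qquad\text{for all }n_1,\dots,n_i\ge0 .
\end{equation}
We start with $b_0=1$. Suppose that $b_{i-1}$ is given, and write $m=m_i$. Let $H$ be the tautological bundle on $\CP^{m-1}$ and let $x=e(H)$. Let $\beta_0,\dots,\beta_{m-1}$ be the basis of $E_0(\CP^{m-1})$ dual to $1,x,\dots,x^{m-1}$. Then $x\cap\beta_l=\beta_{l-1}$ for $l\ge1$, and $x\cap\beta_0=0$. Consider
$$
b'=\sum_{l=0}^{m-1}z_i^l\,(b_{i-1}\times\beta_l)\in K_0(Y_{i-1}\times\CP^{m-1}).
$$
As $z_i^m=0$ in $\overline D$, we have $x\cap b'=z_ib'$. It follows that
$$
[2](x)\cap b'=[2](z_i)\,b'=0,
$$
because $z_i$ is a $2$-torsion point of $F$.

Now $\RP^{2m-1}\to\CP^{m-1}$ is the circle bundle of $H^{\otimes2}$, whose Euler class is $[2](x)$. By the Gysin sequence, $b'$ is the image of a class $b_i\in K_0(Y_i)$. The bundle $H$ pulls back to $\xi_i\otimes\CC$, so $x$ pulls back to $x_i$. Hence
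$$
\langle x_1^{n_1}\cdots x_i^{n_i},b_i\rangle=\langle x_1^{n_1}\cdots x_{i-1}^{n_{i-1}}x^{n_i},b'\rangle=z_i^{n_i}\langle x_1^{n_1}\cdots x_{i-1}^{n_{i-1}},b_{i-1}\rangle,
$$
which proves (\ref{evaluation}). Finally $P(z)=\langle P(x),b_k\rangle=0$.
\end{proof}

Membership in the ideal of Proposition \ref{detection} is hard to test directly, because reducing modulo $\theta$ trades each factor $2$ for a power series and cancellations may occur. For a power of a polynomial we avoid this by differentiating.

\begin{Lemma}\label{derivative}
Let $P\in\ZZ[Z]$ be nonzero and homogeneous, and suppose that $P^T\in(\theta,Z_1^{m_1},\dots,Z_k^{m_k})$. Let $h\ge0$ and $\rho=h(2^k-1)$. If $\gamma_i<m_i-\rho$ for all $i$, then the coefficient of $Z^\gamma$ in $P^{T+\rho}$ is divisible by $2^{h+1}$.
\end{Lemma}

\begin{proof}
We may assume that $m_i>\rho$ for all $i$. Put $A=W[[Z]]$ and $B=W[1/2][[Z]]$. Let $I$ be the ideal of $B$ generated by the $Z_i^{m_i}$, and $J$ the one generated by the $Z_i^{m_i-\rho}$. For $f\in B$ define the divided derivatives $\partial^\alpha f$ by
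$$
f(Z+S)=\sum_\alpha(\partial^\alpha f)(Z)\,S^\alpha,\qquad S=(S_1,\dots,S_k).
$$
They preserve $A$, and they map $I$ into $J$ when $|\alpha|\le\rho$. By hypothesis $f=P^T/\theta$ lies in $A+I$. So $\partial^\beta f\in A+J$ for $|\beta|\le\rho$.

Write $P(Z+S)=P(Z)+\Phi$, where $\Phi$ lies in the ideal $(S_1,\dots,S_k)$ of $\ZZ[Z,S]$. In $B[1/P][[S]]$ we have
$$
\frac{P(Z)^{T+\rho}}{\theta(Z+S)}=f(Z+S)\,\frac{P(Z)^{T+\rho}}{P(Z+S)^{T}}=f(Z+S)\sum_{l\ge0}\binom{-T}{l}\Phi^l\,P(Z)^{\rho-l}.
$$
Only the terms with $l\le\rho$ contribute in degree at most $\rho$ in $S$, and these are polynomials with integer coefficients. Therefore
$$
P^{T+\rho}\,\partial^\alpha(1/\theta)\in A+J\qquad\text{for }|\alpha|\le\rho .
$$
Choose $\alpha$ as in Lemma \ref{ring}. The constant term of $\partial^\alpha(1/\theta)$ is $c_\alpha$, so the lowest homogeneous component of the left-hand side is $c_\alpha P^{T+\rho}$. The monomial $Z^\gamma$ occurs in no element of $J$. Hence its coefficient in $c_\alpha P^{T+\rho}$ lies in $W$, and the claim follows from $\nu(c_\alpha)\le-h-1$.
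\end{proof}

Together these results give an obstruction which is stated with integers alone.

\begin{Theorem}\label{divisibility}
Let $k\ge2$ and $T\ge1$. Suppose that the bundle $\bigoplus_{i<j}(\xi_i\otimes\xi_j)^{\oplus2T}$ on $\RP^{2m_1-1}\times\dots\times\RP^{2m_k-1}$ has a nowhere vanishing continuous section. Let $h\ge0$ and $\rho=h(2^k-1)$. If $\gamma_i<m_i-\rho$ for all $i$, then the coefficient of $Z^\gamma$ in $\Delta^{T+\rho}$ is divisible by $2^{h+1}$.
\end{Theorem}

\begin{proof}
Put $L_i=\xi_i\otimes\CC$. The given bundle is the real bundle underlying $\bigoplus_{i<j}(L_i\otimes L_j^{-1})^{\oplus T}$, so its Euler class $\prod_{i<j}(x_i-_Fx_j)^T$ vanishes. The series $X-_FX'$ vanishes for $X=X'$ and has linear part $X-X'$, so it is a unit times $X-X'$. Thus $\Delta(x)^T=0$, and we apply Proposition \ref{detection} and Lemma \ref{derivative}.
\end{proof}

\section{Isotropic subspaces}

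We now answer Problem \ref{problem1}. Bilinearity plays no role in the upper bound, so we prove it in the setting of \cite{BK}.

\begin{Theorem}\label{frames}
Let $k,t\ge2$ and
$$
n\ge\frac{(k-1)t}{2}+k^22^k\log_2(kt).
$$
Let $f:S^{n-1}\times S^{n-1}\to\RR^t$ be continuous and odd in each variable. Then there are orthonormal vectors $v_1,\dots,v_k\in\RR^n$ with $f(v_i,v_j)=0$ for all $i<j$.
\end{Theorem}

\begin{proof}
Put $g(v,w)=(v\cdot w,\,f(v,w))\in\RR^{t+1}$. We look for unit vectors with $g(v_i,v_j)=0$ for $i<j$. Set
$$
h=\lfloor(k-1)\log_2(kt)\rfloor,\qquad\rho=h(2^k-1).
$$
We have $(k+1)\rho\le(k^2-1)(2^k-1)\log_2(kt)$ and $2k\le(k^2+2^k-1)\log_2(kt)$. Adding these inequalities, we see that the hypothesis gives
\begin{equation}\label{room}
n\ge\frac{(k-1)t}{2}+(k+1)\rho+2k .
\end{equation}

If $\rho\ge t/2$, then $n>(k-1)(t+1)$ by (\ref{room}). In this case the vectors can be chosen one at a time. Indeed, by the Borsuk--Ulam theorem the odd map $w\mapsto(g(v_i,w))_{i<j}$ from $S^{n-1}$ to $\RR^{(j-1)(t+1)}$ has a zero $v_j$ for every $j\le k$.

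Assume from now on that $\rho<t/2$. Let $T$ be the least integer such that $2T\ge t+1$ and $T+\rho$ is even, and write $T+\rho=2s$. Then $T\le t/2+2$, so
$$
2s\le t/2+\rho+2\le 2t .
$$
Put $m=(k-1)s+\rho+1$. By (\ref{room}),
$$
2m\le(k-1)(t/2+\rho+2)+2\rho+2\le n,
$$
so we may restrict $g$ to the unit sphere of a subspace $\RR^{2m}\subset\RR^n$.

Suppose that the required vectors do not exist. Each coordinate of $g(v_i,v_j)$ defines a section of $\xi_i\otimes\xi_j$ on $(\RP^{2m-1})^k$. After adding zero coordinates, these sections form a nowhere vanishing section of $\bigoplus_{i<j}(\xi_i\otimes\xi_j)^{\oplus2T}$. Since $(k-1)s<m-\rho$, Theorems \ref{divisibility} and \ref{dyson} show that $2^{h+1}$ divides
$$
\frac{(ks)!}{(s!)^k}=\prod_{i=2}^k\binom{is}{s}.
$$
By Kummer's theorem, a power of $2$ which divides $\binom{is}{s}$ is at most $is$. Hence $2^{h+1}\le(ks)^{k-1}\le(kt)^{k-1}$, contrary to the choice of $h$.
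\end{proof}

\begin{Theorem}\label{main}
For all $k,t\ge2$ we have
$$
\frac{(k-1)t}{2}+k\le N_\RR(t,k)\le\Big\lceil\frac{(k-1)t}{2}+k^22^k\log_2(kt)\Big\rceil .
$$
In particular $N_\RR(t,k)=N_\CC(t,k)+O(\log t)$ for fixed $k$. Moreover, for every $\varepsilon>0$ the ratio $N_\RR(t,k)/N_\CC(t,k)$ tends to $1$ as $t\to\infty$, uniformly for $2\le k\le(1-\varepsilon)\log_2t$.
\end{Theorem}

\begin{proof}
The lower bound is in Proposition \ref{elementary}. For the upper bound, apply Theorem \ref{frames} to $f=(\omega_1,\dots,\omega_t)$. The forms are alternating, so the vectors $v_1,\dots,v_k$ span an isotropic subspace. For the last statement, note that $k2^k\log_2(kt)=o(t)$ in the given range.
\end{proof}

\begin{Remark}
Bilinear forms are odd in each variable, so the leading term in Theorem \ref{frames} is sharp as well. In terms of Lie algebras, let $\mathfrak g$ be real and nilpotent of class two, with $\dim[\mathfrak g,\mathfrak g]=t$. Theorem \ref{main} says that $(k-1)t/2+O(\log t)$ independent generators force an abelian ideal of dimension $t+k$.
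\end{Remark}

\section{The constant rank case}

For Problem \ref{problem2} we use Theorem \ref{divisibility} with $k=2$. Recall that $\widetilde{KO}(\RP^d)$ is a finite cyclic group generated by $\lambda=[\xi]-1$ (see \cite[Theorem 7.4]{Ad}). The following lemma restricts the stable class of a bundle of small rank. Its first step, the passage to a product of two projective spaces, is the one used in \cite{As} and \cite{Da}.

\begin{Lemma}\label{stable}
Let $\cV$ be a real vector bundle of rank $g$ on $\RP^d$ with $[\cV]-g=u\lambda$, where $u\in\ZZ$. Let $h\ge0$ be an integer with $d\ge g+18h+5$. Then
$$
u\equiv u_0\pmod{2^{h+2}}\qquad\text{for some }\ -6h-1\le u_0\le g+6h+2 .
$$
\end{Lemma}

\begin{proof}
We may add to $u$ any common multiple of $2^{h+2}$ and of the order of $\lambda$, so we take $u$ as large as needed. Write $u+\epsilon=2U$ with $\epsilon\in\{0,1\}$. Add to $\cV$ the bundle $\xi^{\oplus\epsilon}$ and, if necessary, a trivial line bundle. This gives a bundle $\cV'$ of even rank $2G\le g+2$ and of reduced class $2U\lambda$.

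The bundles $\cV'\oplus\RR^{2(U-G)}$ and $\xi^{\oplus2U}$ are stably isomorphic and have the same rank, which is greater than $d$. So they are isomorphic. Put
$$
\rho=3h,\qquad i=G+2\rho+1,\qquad m=i+\rho+1 .
$$
Then $2m-1=2G+18h+3\le d$. On $\RP^{2m-1}\times\RP^{2(U-G)-1}$, the inclusions $\xi_2\subset\RR^{2(U-G)}\subset\xi_1^{\oplus2U}$ give a nowhere vanishing section of $(\xi_1\otimes\xi_2)^{\oplus2U}$.

We apply Theorem \ref{divisibility} to the monomial $Z_1^iZ_2^{U+\rho-i}$. This is allowed because $i<m-\rho$ and $U+\rho-i<(U-G)-\rho$. We find that $2^{h+1}$ divides $\binom{N}{i}$, where $N=U+\rho$.

Choose $l_0\in\{0,\dots,i-1\}$ with $\nu(N-l_0)$ maximal. For every other $l$ in this range, $\nu(N-l)\le\nu(l-l_0)$. Therefore
$$
h+1\le\nu\binom Ni\le\nu(N-l_0)+\nu\big(l_0!\,(i-1-l_0)!\big)-\nu(i!)\le\nu(N-l_0).
$$
So $U\equiv l_0-\rho\pmod{2^{h+1}}$, and $u_0=2(l_0-\rho)-\epsilon$ has the required properties.
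\end{proof}

\begin{Theorem}\label{constant}
For all $1\le r\le a\le b$ we have
$$
b-r+1\le l_\RR(r;a,b)\le b-r+18\lfloor\log_2b\rfloor+5 .
$$
Whenever $b$ is a power of $2$, there are $r$ and $a$ with $l_\RR(r;a,b)\ge b-r+2\log_2b$.
\end{Theorem}

\begin{proof}
The two lower bounds are in Example \ref{banded}. A space of constant rank $r$ and dimension $d+1$ defines a map $\xi^{\oplus a}\to\RR^b$ of constant rank on $\RP^d$. Its kernel $\cK$, image $\cE$ and cokernel $\cQ$ are bundles of ranks $a-r$, $r$ and $b-r$, and
\begin{equation}\label{sums}
\cK\oplus\cE\cong\xi^{\oplus a},\qquad\cE\oplus\cQ\cong\RR^b .
\end{equation}

We first check the known bound $d<b$. Let $y=w_1(\xi)$ and suppose that $d\ge b$. The identity $w(\cE)w(\cQ)=1$ then holds in the polynomial ring $\FF_2[y]$, so $w(\cE)=1$. Hence $w(\cK)=(1+y)^a$ and $w_a(\cK)\ne0$, which is impossible for a bundle of rank $a-r$.

Now let $h=\lfloor\log_2b\rfloor$ and suppose that $d\ge b-r+18h+5$. Since $d<b$, we have $r>18h+5$. Write the reduced class of $\cQ$ as $v\lambda$. By (\ref{sums}) the reduced class of $\cK$ is $(a+v)\lambda$. Both bundles have rank at most $b-r$, so Lemma \ref{stable} applies to both. It gives $a+v\equiv u_0$ and $v\equiv v_0$ modulo $2^{h+2}$, where
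$$
-6h-1\le u_0\le a-r+6h+2,\qquad-6h-1\le v_0\le b-r+6h+2 .
$$
Thus $a+v_0-u_0$ is divisible by $2^{h+2}$. On the other hand,
$$
0<r-12h-3\le a+v_0-u_0\le a+b-r+12h+3<2b<2^{h+2}.
$$
This contradiction shows that $d+1\le b-r+18h+5$.
\end{proof}

\section{Closing remarks and open questions}

We have not tried to optimize the constants. The logarithmic term in Theorem \ref{constant} is necessary, but we have not shown the same for Theorem \ref{main}.

Theorem \ref{main} says nothing new once $k\ge\log_2t$. The factor $2^k$ comes from the order of $2$ in the ring $D$. Example \ref{quaternions} shows that the real and complex thresholds can have different growth when $t$ is fixed and $k\to\infty$. The range in which $k$ and $t$ are comparable governs the smallest possible dimension of a largest abelian subalgebra in a real nilpotent Lie algebra of class two and given dimension. We leave that range open.

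Finally, Proposition \ref{detection} and Lemma \ref{derivative} are not specific to the polynomial $\Delta$. For alternating forms in $p$ arguments the relevant polynomial is the product of all the sums $Z_{i_1}+\dots+Z_{i_p}$. We lack a substitute for Dyson's identity which would bound the $2$-adic valuation of the central coefficients of its powers. We nevertheless expect the dimension count to give the right answer.

\begin{Conjecture}
Fix $k>p\ge3$. The least $n$ such that any $t$ alternating $p$-linear forms on $\RR^n$ vanish on a common subspace of dimension $k$ is $\frac1k\binom kp\,t+O(\log t)$.
\end{Conjecture}

\end{document}
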